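# Proof of the Ergodic Hypothesis for an Infinite Gas of Hard Balls with Random Masses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider infinitely many elastically colliding balls of unit diameter in $\mathbb R^d$, $d\ge3$, in thermal equilibrium at a small, fixed density. The masses are independent, and their law gives the interval $(0,x]$ the probability $x^{a+o(1)}$, where $d/2<a<d-1/2$. We prove that the flow is ergodic and weakly mixing. There is no noise, no added force, and no limit in the parameters. The proof uses neither invariant manifolds nor a local ergodic theorem. It combines a shadowing property of hard ball systems with the strong instability of one very light ball.

Primary subject classification: 37D50

Secondary subject classification: 37A60, 82C05

## §1. Introduction

For a fixed number $N$ of hard balls on a torus, Boltzmann's ergodic hypothesis is a theorem. The case $N=2$ is due to Sinai [Sin(1970)] and to Sinai and Chernov [S-Ch(1987)]. After work of Krámli, Simányi and Szász (see [K-S-Sz(1991)], [S-Sz(1999)]), Simányi proved it for all $N$ and all masses, first under the Chernov–Sinai Ansatz [Sim(2009)] and then without it [Sim(2013)].

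Boltzmann's hypothesis, however, concerns the limit $N\to\infty$ at fixed density; see the discussion in [B-G-Sz-T(2020)]. The theorems above give no control of the averaging time as $N$ grows. What statistical mechanics needs is the ergodicity of the infinite gas.

The infinite hard ball flow was constructed by Alexander [A(1976)], and its space-time entropy was studied in [S-Ch(1986)]. The classical ergodicity results for infinite systems concern the ideal gas [V-Sin(1971)], hard rods on a line [Sin(1972)], [A-G-L(1975)], and independent particles among fixed scatterers [G-L(1974)]. All of these reduce to independent motions. For interacting particles, the usual remedy is to add noise to the dynamics [O-V-Y(1993)], [F-F-L(1994)]. We know of no published proof of ergodicity for an infinite hard ball gas in three dimensions.

As in [Sim(2009)], our balls have a common diameter and different masses. The masses are drawn independently from a probability measure $\pi$ on $(0,1]$ such that

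$$
\lim_{x\to0}\frac{\log\pi((0,x])}{\log x}=a,\qquad \frac d2<a<d-\frac12. \tag{1.1}
$$

Let $\mu$ be the Gibbs measure with activity $\rho$, unit temperature and zero mean velocity, and let $\{S^t\}$ be the flow of elastic collisions (see §2).

**Theorem.** *Let $d\ge3$ and assume (1.1). There is a $\rho_0=\rho_0(d,a)>0$ such that for every $0<\rho<\rho_0$ the infinite hard ball flow $(\{S^t\},\mu)$ is ergodic and weakly mixing.*

**Remark 1.1.** In $\mathbb R^3$ one may take $\pi(dm)=2m\,dm$. One may also take $\pi=(1-\epsilon)\delta_1+2\epsilon m\,dm$ for any $\epsilon\in(0,1)$. This is a gas of identical balls with an arbitrarily small fraction of lighter ones.

**Remark 1.2.** The averaging time is independent of the number of balls. Let $S_L^t$ be the flow in the box $[-L,L]^d$. For $f\in L^2(\mu)$ and $\epsilon>0$ there are $T_0,L_0$ such that

$$
\Big\|\frac1T\int_0^Tf\circ S_L^t\,dt-\int f\,d\mu\Big\|_2<\epsilon\qquad\text{for all }T\ge T_0,\ L\ge L_0 .
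$$

For one large $T$ this follows from the Theorem and Proposition 2.2. Longer intervals are cut into pieces of that length.

**Remark 1.3.** The proof needs arbitrarily light balls. It does not cover exactly equal masses, and it does not give strong mixing. The lower bound on $a$ provides a finite speed of propagation. The upper bound ensures that light balls are not too rare.

### The Organization of the Paper

Section 2 contains the construction of the flow and of a percolating network of mutually visible balls.

In §3 we show that noise of size $\delta=T^{-M}$ cannot be detected during time $T$, because noisy orbits are shadowed by true ones. Consequently, every eigenfunction $h$ is close to a function that is, *up to polynomially small errors*, both invariant under the flow and insensitive to $\delta$-displacements of any ball.

In §4 we prove Main Lemma 4.1. A very light ball is so fast that it magnifies a $\delta$-displacement to unit size before the other balls have moved. We can therefore choose its collisions at will. We steer it from far away to a given pair of balls, let it push them apart, and steer it back. The value of $h$ survives this round trip.

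In §5 we deduce that $h$ is unchanged by the removal of any ball, and hence is constant. Appendix I lists the constants, and Appendix II contains the estimates for the orbit of the light ball.

Several ideas come from earlier work. The monotone quadratic form is Wojtkowski's [W(1988)]. Alternating modifications of the past and the future go back to Hopf, and the coding of orbits by itineraries is that of open billiards [M(1991)]. Vanishing masses were used for a different purpose in [S-Sz(1999)]. Fast chaotic variables act as noise in [Ch-D(2009)] and [C-L-O(2023)]. The transport of a rare, mobile object resembles the path arguments for kinetically constrained models [C-M-R-T(2008)].

## §2. Prerequisites

### The Gibbs measure

A ball is a triple $\zeta=(q,v,m)$. Let $d\zeta$ be the measure under which $q$ has Lebesgue distribution, $m$ has law $\pi$, and $v$ is a centered Gaussian with covariance $m^{-1}I$. A configuration $\omega$ is a set of balls whose centers are at mutual distances at least $1$. A point is *free* if its distance from the centers exceeds $1$.

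For small $\rho$ there is a unique probability measure $\mu$ with

$$
\mathbb E\sum_{\zeta\in\omega}F(\omega-\zeta,\zeta)=\rho\,\mathbb E\int_{q\text{ free}}F(\omega,\zeta)\,d\zeta\qquad(F\ge0). \tag{2.1}
$$

It is translation invariant and has a trivial tail, so it is mixing under translations. Given the configuration outside a bounded region, the configuration inside is dominated by the Poisson process of intensity $\rho\,d\zeta$. Given the centers, the pairs $(v,m)$ are independent and identically distributed. For these facts see [D(2019)].

### The flow

Under $S_L^t$, the balls with centers in $\Lambda_L=[-L,L]^d$ move and collide elastically. Their centers are reflected by $\partial\Lambda_L$. The other balls are frozen and act as scatterers. This finite semi-dispersing billiard is defined almost everywhere and preserves $\mu$.

**Proposition 2.2.** *There is a $\gamma=\gamma(d,a)>0$ such that, for $L'\ge L$, the following holds with probability $1-O(L^{-\gamma})$. For $|t|\le L^\gamma$, every ball of $S_{L'}^t\omega$ in $\Lambda_L$ has energy at most $\log^2L$, and $S_L^t\omega=S^t_{L'}\omega$ in $\Lambda_{L/2}$.*

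**Proof.** Put $m_*=L^{-2+6\gamma}$. By stationarity, the expected number of balls lighter than $m_*$ that start in $\Lambda_L$ or enter it is at most

$$
CL^d\pi((0,m_*])+CL^{d-1+\gamma}\int_0^{m_*}m^{-1/2}\,d\pi .
$$

This is $O(L^{-\gamma})$ for small $\gamma$, since $2a>d$. Similarly, the expected number of initial states, entries and collisions in $\Lambda_L$ that produce an energy above $\log^2L$ decays faster than any power of $L$. Outside these events, all speeds in $\Lambda_L$ are at most $W=L^{1-2\gamma}$.

At the times $k/W$, connect centers at distance at most $4$. Since $\rho$ is small, the cluster sizes have exponential tails. So, with the required probability, all clusters meeting $\Lambda_L$ at these times have at most $\log^2L$ balls. Between two such times the clusters evolve independently. The region where the two flows agree therefore shrinks by at most $C\log^2L$ in each of the $L^{1-\gamma}$ steps. ∎

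By the Borel–Cantelli lemma, $S^t\omega=\lim_kS^t_{2^k}\omega$ exists almost surely. This is the flow of the Theorem. It preserves $\mu$ and is continuous in measure. Approximation by local functions gives

$$
\sup_{|t|\le L^\gamma}\|f\circ S^t_L-f\circ S^t\|_2\to0\qquad(f\in L^2(\mu)). \tag{2.3}
$$

### Tame sequences

A sequence of random configurations $\omega_k$ is *tame* if $\mu(Z_k)\to0$ implies $\mathbb P(\omega_k\in Z_k)\to0$. We allow $\omega_k$ to be defined only on an event. Two sequences are *close* if, in every bounded region, their balls can be matched so that the differences tend to zero in probability.

**Lemma 2.4.** *If $\omega_k$ and $\omega_k'$ are tame and close, then $f(\omega_k)-f(\omega_k')\to0$ in probability for every measurable $f$.*

**Proof.** This is clear for continuous local functions. These are dense for convergence in $\mu$-measure, and tameness controls the approximation error. ∎

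### The network

Put $l=\theta/\rho$, where $\theta=\theta(d)$ is small, and put $D=100d$. For $z\in\mathbb Z^d$, let $B_z$ be the box of side $l$ centered at $c_z=lz$. Let $\mathbf i$ be the first coordinate vector. Fix $m_1>0$ with $\pi([m_1,1])\ge1/2$, and call a ball *heavy* if $m\ge m_1$.

- Two balls are *joined* by an *edge* if their distance lies in $[\theta l,3Dl]$ and all other centers are farther than $10$ from the segment between them.
- A ball in $B_z$ is *regular* if, in every box $B_{z'}$ with $|z'-z|\le2D$, it is joined to all but a fraction $1/(4d)$ of the heavy balls.
- A box is *good* if it contains at least $N_0=c_0\theta l^{d-1}$ heavy balls, all but a fraction $1/(4d)$ of which are regular. Here $c_0=c_0(d)>0$ is small.

These definitions give the following extension property.

**(E)** *Given at most $d$ regular balls in boxes within distance $2D$ of $z$, at least half of the heavy balls of a good box $B_z$ are regular and joined to all of them.*

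We also need a stable version of goodness. Call a pair of points *obstructed* if their distance is below $\theta l+2$, or if their segment passes within $12$ of another ball center or box center. The site $z$ is *open* if the boxes within distance $5D$ of $z$ satisfy these conditions:

1. Each contains at least $N_0$ heavy centers farther than $1$ from its boundary.
2. At most $(N_0/8d)^2$ pairs of their balls are obstructed.
3. At most $N_0/(8d)$ of their balls form an obstructed pair with $c_z$, and no ball center is within $12$ of the segments from $c_z$ to the neighboring box centers.

If $z$ is open, then counting obstructed pairs shows that all boxes within distance $2D$ of $z$ are good. They remain good if every center is moved by less than $1$. They also remain good if a ball is inserted within $1$ of $c_z$ or of another box center, and a ball inserted within $1$ of $c_z$ is regular.

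Openness depends only on the balls within $6Dl$ of $c_z$. Given the balls farther away, it fails with probability at most $C\theta+o(1)$ as $l\to\infty$. Indeed, every cube of side $3$ contains a heavy center with conditional probability at least $c\rho$, whatever happens outside it; this gives (1). Conditions (2) and (3) follow from Poisson domination and Markov's inequality, because $\rho l=\theta$.

For small $\theta$, Peierls' argument now gives exponential tails for the $*$-connected clusters of closed sites. The outer boundary of such a cluster is connected [T(2013)], so lattice paths can be routed around it. We obtain the following standard consequences.

- There is a unique infinite open cluster $\mathcal C$, and it has positive density.
- With probability tending to one, any two sites of $\mathcal C\cap[-R,R]^d$ are connected by an open path of length at most $R(\log R)^C$.
- With probability at least $0.9$, a site $z$ is connected to infinity by open sites in $\{z':z'_1\le z_1\}$.

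A *standard edge at $z$* joins a regular heavy ball of $B_z$ to a regular heavy ball of $B_{z+D\mathbf i}$. Two edges are *adjacent* if they share a ball and the angle between them there is at most $135^\circ$. By (E), standard edges at equal or neighboring sites are linked by a chain of adjacent edges of bounded length, provided that the boxes involved are good.

An edge is *active* if a chain of adjacent edges links it to a standard edge at a site of $\mathcal C$.

## §3. Almost Invariant Functions

From now on, $h$ is an eigenfunction: $h\circ S^t=e^{i\lambda t}h$. We must show that $h$ is constant. Since $|h|$ is invariant, we may truncate and assume $|h|\le1$.

Put $T=L^\gamma$, $\tau=T^{-1/2}$ and $\delta=T^{-M}$. The *grid* is $\tau\mathbb Z\cap[-1,1]$.

**Proposition 3.1.** *For a suitable $M=M(d,a)$ there are functions $g_t$ and sets $\mathcal B_t$, indexed by the grid, with $\mu(\mathcal B_t)\le CT^{-1/4}$ and the following properties.*

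(i) *$\sup_t\|g_t-e^{-i\lambda t}h\|_2\to0$ as $T\to\infty$.*

(ii) *If $\omega\notin\mathcal B_t$, then $|g_{t'}(S_L^{t'-t}\omega)-g_t(\omega)|\le T^{-1/8}$ for all grid times $t'$.*

(iii) *If $\omega\notin\mathcal B_t$ and $\omega'$ is obtained by moving one center by at most $\delta$ within $\Lambda_L$, then $|g_t(\omega')-g_t(\omega)|\le T^{-1/8}$.*

Condition on the frozen balls, and on the number $N$ and the masses of the moving balls. The positions are then uniform on an allowed subset of $\mathbb R^{dN}$.

Let $G$ be convolution in all positions with the Gaussian of covariance $\delta^2I$. Define $Pf$ by extending $f$ by zero, applying $G$, and restricting to the allowed set. Then $P$ is self-adjoint on $L^2(\mu)$ and $0\le P\le1$. Put $Uf=f\circ S_L^\tau$.

**Lemma 3.2 (Shadowing).** *If $M=M(d,a)$ is large, then for $f,f'\in L^2(\mu)$,*

$$
\sup_{j\tau\le T}\big|\langle(PU)^jf,f'\rangle-\langle U^jf,f'\rangle\big|\to0 .
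$$

**Proof.** We may assume that $f$ and $f'$ are bounded, local and Lipschitz. All exponents below depend only on $d$ and $a$.

*Regular orbits.* With probability $1-o(1)$, the number $N$, the total energy and the inverse masses are at most $T^{C}$. Divide time into steps of length $\vartheta\approx T^{-C'}$, with $\tau/\vartheta$ an integer.

At a given time, the probability that two different contacts are within reach during one step is at most $T^{C}\vartheta^2$. For large $C'$, this occurs at none of the $T/\vartheta$ steps, with probability $1-o(1)$.

Each step is then a free motion with at most one reflection. Its singular data are tangency and contact at an end of the step. They are zeros of explicit polynomials of bounded degree, so a sufficiently small polynomial neighborhood of them is also avoided with probability $1-o(1)$.

Call the remaining orbits $x_k=(q_k,v_k)$, $0\le k\le K=j\tau/\vartheta$, *regular*. For some exponent $B$, the time-$\vartheta$ map $\Phi$ is smooth on the $T^{-B}$-neighborhood of each $x_k$, and its first two derivatives there are at most $T^B$.

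*The boundary value problem.* Fix the Gaussian displacements $z_k$, which vanish unless $k\vartheta\in\tau\mathbb Z$. We may assume $|z_k|\le\delta^{1/2}$. We look for a noisy orbit with the same initial and final positions:

$$
\tilde x_{k+1}=\Phi\big(\tilde x_k+(z_k,0)\big),\qquad \tilde q_0=q_0,\quad\tilde q_K=q_K. \tag{3.3}
$$

Let $\mathcal M$ be the linearization of this system at the true orbit. We claim that $\|\mathcal M^{-1}\|\le T^C$.

We use the norm defined by the masses and the form $Q=\langle\delta q,\delta v\rangle$. For a solution of the variational equation, $\dot Q=\|\delta v\|^2$ between collisions. At a collision, $Q$ does not decrease and $\|\delta q\|$ is preserved; see [W(1988)] or Appendix II of [Sim(2009)].

By linearity, it suffices to consider a solution that has one jump, of size $b$, and has $\delta q=0$ at both ends. Let $Y$ be its maximal norm at the times $k\vartheta$. Since $Q$ vanishes at both ends,

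$$
\int\|\delta v\|^2dt\le C(Yb+b^2).
$$

Moreover, $\|\delta q\|\le b+\int\|\delta v\|\,dt$, and $\delta v$ is constant for a time at least $T^{-C}$ next to each $k\vartheta$. Hence $Y\le T^C(\sqrt{Yb}+b)$, which proves the claim.

*Comparison of measures.* For large $M$, the implicit function theorem solves (3.3) within distance $T^C\delta^{1/2}$ of the true orbit. The solution is unique in a neighborhood of radius $T^{-C}$. The same uniqueness, applied to the noiseless problem, shows that $x_0\mapsto\tilde x_0$ is injective on regular orbits.

The Jacobian of this map is

$$
\frac{\det(\partial q_K/\partial v_0)}{\det(\partial\tilde q_K/\partial\tilde v_0)}=\frac{\det\mathcal M}{\det\tilde{\mathcal M}}=1+O(T^C\delta^{1/2}),
$$

because the dimension of $\mathcal M$ is at most $T^C$. The energy changes by $o(1)$. Thus the map preserves $\mu$ up to a factor $1+o(1)$, and its image has measure $1-o(1)$. The two orbits are close at both ends. Changing variables and averaging over the $z_k$ proves the lemma. ∎

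**Proof of Proposition 3.1.** Put $f_j=(PU)^jh$. We have $\|f_j\|\le\|h\|$. Therefore Lemma 3.2 and (2.3) give $\|f_j-e^{i\lambda j\tau}h\|\to0$, uniformly for $j\tau\le T$.

The nonnegative numbers $D_j=\|f_j\|^2-\|f_{j+1}\|^2$ have sum at most $1$. Hence there is a $j_0$ such that

$$
\sum_{|j-j_0|\le2/\tau}D_j\le C/T .
$$

Define $g_t=e^{-i\lambda j_0\tau}f_{j_0-t/\tau}$. This gives (i).

Since $0\le P\le1$, we have $\|f_{j+1}-Uf_j\|^2\le D_j$. The sum of these norms over the block is at most $CT^{-1/4}$. Chebyshev's inequality gives (ii).

For (iii), let $F$ be the extension of $Uf_j$ by zero. Let $\operatorname{osc}_i$ be the largest change of $GF$ when the $i$-th center is moved by at most $\delta$. Apply the Sobolev inequality in that center, and then Plancherel's formula. With $C=C(d)$,

$$
\sum_i\|\operatorname{osc}_i\|^2\le C\int\delta^2|\xi|^2(1+\delta^2|\xi|^2)^de^{-\delta^2|\xi|^2}|\hat F|^2\le C\big(\|F\|^2-\|GF\|^2\big)\le CD_j .
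$$

Chebyshev's inequality completes the proof. ∎

## §4. The Round Trip of a Light Ball

For an edge $e=\{i,j\}$, put $d_e=|q_i-q_j|-2$. Let $A_e$ be the vector of momenta with entries $\nu$ at $i$ and $-\nu$ at $j$, where $\nu=(q_i-q_j)/|q_i-q_j|$.

**Main Lemma 4.1.** *For almost every choice of the centers and the masses, and for any two active edges $e,e'$, the function $h$ is almost surely invariant under all shifts of the momenta by multiples of*

$$
A=A_e/d_e-A_{e'}/d_{e'} .
$$

The proof occupies this section.

### The scales

By (1.1), we can choose $\alpha,\beta$ and then a small $\eta>0$ such that

$$
2a/d<\alpha<2a\beta,\qquad\alpha+\beta<2 .
$$

Indeed, take $\beta$ slightly above $1/d$ and $\alpha$ slightly above $2a/d$. In particular $1<\alpha<2$ and $\beta<1$.

Let $V\to\infty$ along a sequence on which $\pi([(2V)^{-2},V^{-2}])\ge V^{-2a-\eta}$. Such a sequence exists by (1.1). Put

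$$
R=V^\alpha,\qquad w=V^{-\beta},\qquad T=V^{A_0},\qquad\chi=\log^2V,
$$

where $A_0=A_0(d,a)$ is large. We write $O^*(x)$ for $O(x\log^CV)$.

Let $n=\lceil3\log(1/\delta)/\log l\rceil$, and let $r$ be the least even number with $l^{-r/2}\le1/(2V)$. Both are $O(\log V)$. The light ball will have mass $\kappa^2$, where $1/(2V)\le\kappa\le1/V$.

### Itineraries

Consider balls with masses bounded below and with *nominal centers* $y_i$. An *itinerary* is a sequence $i_1,\dots,i_K$, with $K=O(\log V)$, whose consecutive pairs are successively adjacent edges of the nominal configuration. Bouncing back and forth on an edge is allowed.

We also prescribe the incoming and outgoing directions of the light ball. They are within $2^\circ$ of $y_{i_1}-y_{i_2}$ and of $y_{i_{K-1}}-y_{i_K}$, respectively.

The *incoming data* are $\xi=((q_i,p_i),u,t)$, defined as follows.

- $(q_i,p_i)$ are the time-zero positions and momenta of the free motions of the balls before the interaction.
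- $u/\kappa$ is the incoming speed of the light ball. Its energy is $E=u^2/2$.
- $t$ is the time at which its incoming line, traversed at that speed, crosses the perpendicular hyperplane through $y_{i_1}$.

The *outgoing data* are defined symmetrically. We work in the domain

$$
|q_i-y_i|\le\chi w,\qquad|v_i|\le\chi,\qquad1/4\le u\le4,\qquad|t|\le\chi w. \tag{4.2}
$$

The next proposition is proved in Appendix II.

**Proposition 4.3.** *For large $l$ and $V$ the following statements hold.*

(a) *The itinerary, the two directions, and either the incoming or the outgoing data determine a unique orbit near the nominal polygon. The map $F$ from incoming to outgoing data is injective. It preserves $dq\,dp\,dE\,dt$ and the total energy.*

(b) *We have $F(\xi)=\xi+\kappa X(\xi)+O^*(\kappa^2)$, and $X$ is $O^*(1)$-Lipschitz. To define $X$, freeze the balls at $q_i+tv_i$ and take the unit speed billiard path with the given itinerary and directions. Let $\mathcal L$ be its length between the two hyperplanes. Let $I_i$ be the sum of its changes of direction at ball $i$. Then $X$ is given by*

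$$
\dot p_i=-uI_i,\qquad\dot q_i=tuI_i/m_i,\qquad\dot u=\sum_i\langle I_i,v_i\rangle,\qquad\dot t=\mathcal L/u .
$$

(c) *Suppose that two such orbits have the same incoming data, the same incoming direction and the same first $n+1$ letters. Then, before their first collisions, they differ only by a displacement of the light ball of size at most $\delta$. The symmetric statement holds at the outgoing end.*

(d) *For fixed incoming data and direction, the derivative of the outgoing direction with respect to the transversal position of the incoming line has norm at most $(C_1l)^K$, where $C_1=C_1(d)$.*

(e) *Cut the itinerary in the middle of runs of $2r$ bounces on one edge. Up to $O^*(\kappa)$, the field $X$ is then a sum of contributions of the pieces. Each contribution depends only on its own piece and is unchanged by reversing it. Adding two bounces to such a run adds the field of one period of the head-on orbit on that edge.*

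### The set-up

By countability, it suffices to work on an event $\mathcal A$ of the following kind. There are chains of adjacent edges leading from $e$ and from $e'$ to one standard edge $e_*$ at a fixed site $z_0\in\mathcal C$. The balls of these chains are the only ones in prescribed small open sets, and their masses are bounded below. The speeds of the ends of $e$ and $e'$ are less than a fixed $K_0$. Constants may depend on $\mathcal A$.

Let $\omega$ have law $\mu$. Make the following independent choices.

- Nominal centers $y_i=q_i+w\cdot(\text{standard Gaussian})$, for the balls in $\Lambda_L$.
- A *source site* $z_*$, uniform in $[-R,R]^d\cap\mathbb Z^d$.
- The mass $\kappa^2$, with law $\pi$ conditioned on $[(2V)^{-2},V^{-2}]$.
- An energy $E$ uniform in $[1,2]$, and a time $t$ uniform in $[-w,w]$.

Edges, regularity and goodness now refer to the nominal centers. Choose a shortest lattice path from $z_*$ to $z_0$ through sites $z$ for which $B_z$ and $B_{z+D\mathbf i}$ are good. Choose a standard edge at $z_*$ uniformly. By a fixed rule, choose standard edges along the path, ending with $e_*$. The *tube* is the $4Dl$-neighborhood of the box centers on this path and of the two chains.

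Call the sample *quiet* if the following conditions hold.

- $\omega\in\mathcal A$ and $z_*\in\mathcal C$, the above objects exist, and the path has $O^*(R)$ sites.
- $|q_i-y_i|\le\chi w/2$ for all $i$, and $|q_i-y_i|\le w$ for the ends of $e$ and $e'$.
- Under $S_L^t$, $|t|\le2\chi w$, every ball that meets the tube moves by less than $1/10$. The heavy balls and the balls of the chains have speeds at most $\chi/2$.

**Lemma 4.4.** *Up to probability $o(1)$, the sample is quiet whenever $\omega\in\mathcal A$, $z_*\in\mathcal C$, and $|q_i-y_i|\le w$ for the ends of $e$ and $e'$.*

**Proof.** By §2, only the last condition requires an argument. By Proposition 2.2, a ball of mass $m$ has speed $O^*(m^{-1/2})$. Thus only balls with $m\le w^2V^\eta$ matter, and they must start within distance $O^*(wm^{-1/2})$ of the tube.

The tube depends on the masses only through the list of heavy balls. Since $a>d/2$, the expected number of offending balls is at most

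$$
O^*(R)\int_0^{w^2V^\eta}(1+wm^{-1/2})^d\,d\pi\le R\,(w^2V^\eta)^{a-o(1)} .
$$

This tends to zero because $\alpha<2a\beta$. ∎

In a quiet sample, the ends of the edges in the tube move freely, and no other ball approaches these edges. We may therefore change the data of the ends within (4.2), and insert a light ball that follows an itinerary. All other balls keep their orbits under $S_L^t$.

### Ports and links

Consider a standard edge at $z$ whose end in $B_z$ is $i$. A *port* there consists of a random walk and a direction.

The walk starts at $i$ and takes $n$ steps, alternately into $B_{z+D\mathbf i}$ and $B_z$. At each step it chooses uniformly among the regular heavy balls joined to the current one. By (E), each walk has probability at most $(N_0/2)^{-n}$. The direction is uniform within $1^\circ$ of the reversed last step.

A *connector* $\Gamma$ is an itinerary that begins with $2r$ bounces on one standard edge and ends with $2r$ bounces on a standard edge. The *trivial* connector is a single run of $2r$ bounces.

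A *link* is an itinerary consisting of a reversed port, a connector and another port. The two ports prescribe its directions. A *terminal link* consists of two ports at the source edge, with no connector.

We build a sequence of links. Each uses one newly drawn port, and shares its other port with the preceding link. The links are traversed alternately:

- *Forward:* the current data are the incoming data at the old port. The new data are the outgoing data at the new port.
- *Backward:* the current data are the outgoing data at the old port. The new data are the incoming data at the new port.

The sequence begins with a forward terminal link, with data taken from $\omega$, $E$ and $t$. It ends with a backward terminal link.

At each port, choose a grid time uniformly among those at which the light ball is at distance between $3$ and $4$ from the hyperplane, on the free side. Each link gives a *state*, that is, a full configuration, at each of its two ends. The two states of a link lie on one orbit of $S_L^t$. By Proposition 4.3(c), the two states at a shared port differ by a $\delta$-displacement of the light ball.

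Let $X_{\mathcal P}$ be the contribution of a port $\mathcal P$ together with the adjoining $r$ bounces. Let $X_\Gamma$ be the contribution of the remaining part of a connector; it is zero for the trivial connector. Put

$$
\hat\xi=\xi+\kappa X_{\mathcal P}(\xi)\ \text{ for incoming data},\qquad\hat\xi=\xi-\kappa X_{\mathcal P}(\xi)\ \text{ for outgoing data}.
$$

By Proposition 4.3(b) and (e), a non-terminal link acts by

$$
\hat\xi\longmapsto\hat\xi+\varepsilon\kappa X_\Gamma(\hat\xi)+O^*(\kappa^2), \tag{4.5}
$$

where $\varepsilon=1$ for a forward link and $\varepsilon=-1$ for a backward one. The error involves only $u$, $t$ and the balls of that link. By inserting trivial links, we can prescribe every sign. Terminal links change the data by $O^*(\kappa)$.

### The schedule

The round trip has three stages.

*Transport.* Go from the source edge to $e_*$, one site at a time. Each connector consists of its two runs and a chain of bounded length between them. Let $\Delta_k$ be the length that the $k$-th connector contributes to $X_\Gamma$, computed at the nominal centers. Put

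$$
Z_k=\sum_{i\le k}\varepsilon_i\Delta_i,\qquad b=V^{1-\eta}/R .
$$

Choose $\varepsilon_k$ opposite to the sign of $Z_{k-1}$ with probability $(1+b)/2$, and fairly if $Z_{k-1}=0$.

*Pushing.* Take the connector that goes from $e_*$ along the chain to $e$, bounces there $2r$ times, and returns. Take also the same connector with two more bounces on $e$. Traverse the two with opposite signs. By (4.5) and Proposition 4.3(e), this double step adds $\pm\kappa$ times the field of one head-on period on $e$, up to $O^*(\kappa^2)$.

Fix a small $s>0$, depending on $\mathcal A$. Make $\lfloor s/(2\kappa d_e(y))\rfloor$ positive double steps on $e$ and $\lfloor s/(2\kappa d_{e'}(y))\rfloor$ negative double steps on $e'$, evenly interleaved.

*Return.* Go back to the source edge as in the first stage, with new signs.

There are fewer than $V^2$ links. Their itineraries and directions depend only on the nominal centers, the masses and auxiliary randomness.

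Let $\|A\|^2=\sum|A_i|^2/m_i$ and $\varphi=s\|A\|$. Let $c=\sum\langle A_i,v_i\rangle/\|A\|$ be the coordinate of the momenta along $A$. Denote by $\Theta_u\omega$ the configuration in which $c$ is replaced by $c\cos\varphi+u\sin\varphi$. Finally, put

$$
\mathcal U=\sum_i|q_i-y_i|^2/(2w^2),
$$

where the sum is over the balls used in the links.

**Lemma 4.6.** *For quiet samples, outside an event of probability $o(1)$, the data stay in (4.2) throughout the trip, and*

$$
|t|\le Cw,\qquad|\mathcal U-\mathcal U_{\rm initial}|\le C .
$$

*The final time-zero configuration is close to $\Theta_u\omega$, where $u$ is the initial value.*

**Proof.** We stop the construction if the data leave (4.2). The estimates will show that this does not happen.

Consider a transport stage, which has $O^*(R)$ steps. The bias gives $\max_k|Z_k|=O^*(1/b)$ with probability $1-o(1)$. To see this, note that $\exp(b|Z_k|/\log^CV)$ has negative drift when $|Z_k|$ exceeds the step size. For a predictable sequence $a_k=O^*(1)$, Azuma's inequality gives, with probability $1-o(1)$,

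$$
\max_k\Big|\sum_{i\le k}\varepsilon_ia_i\Big|=O^*(\sqrt R+bR)=O^*(V^{1-\eta}).
$$

By (4.5) and the formula for $X$, the increments in one step are

$$
\begin{aligned}
\Delta u&=\varepsilon_k\kappa\,O^*(1)+O^*(\kappa^2),\\
\Delta(ut)&=\varepsilon_k\kappa\big(\Delta_k+O^*(w)\big)+O^*(\kappa^2),\\
\Delta\mathcal U&=\varepsilon_k\kappa\,O^*(1)+O^*(\kappa^2/w),
\end{aligned}
$$

and the coefficients of $\varepsilon_k$ are predictable. Since $\alpha+\beta<2$, both $\kappa/b$ and $R\kappa^2$ are smaller than $w$ by a power of $V$. Hence $u$ and $\mathcal U$ change by $o(1)$, and $t$ changes by $o(w)$. Each ball occurs in boundedly many steps, so its data change by $O^*(\kappa)$.

In the pushing stage, the data follow an Euler scheme on $[0,s]$ with total error $O^*(\kappa)=o(w)$. For the ends of $e$ and $e'$, the corresponding differential equations are

$$
\dot p=uA+O(\epsilon),\qquad\dot u=-\sum\langle A_i,v_i\rangle+O(\epsilon),\qquad\dot q=O(|t|),
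$$

$$
\frac{d}{ds}(ut)=\frac{d_e(q+tv)}{d_e(y)}-\frac{d_{e'}(q+tv)}{d_{e'}(y)}+t\dot u=O(\epsilon).
$$

Here $\epsilon=|t|+\max|q_i-y_i|$, with the maximum over these ends. For small $s$, Gronwall's inequality keeps $\epsilon=O(w)$ and $u\in[1/2,3]$. Thus $\mathcal U$ changes by $O(1)$. In the limit, the pair $(c,u)$ rotates through the angle $\varphi$. The data of the other balls change by $O^*(\kappa)$. ∎

Call the sample *successful* if it is quiet and the conclusions of Lemma 4.6 hold. Let $\omega_k,E_k,t_k$ be the data after $k$ links. Let $\mathcal Y$ consist of the nominal centers, the masses, $z_*$, $\kappa$, and all the choices that define the links.

**Lemma 4.7.** *On successful samples, the law of $(\mathcal Y,\omega_k,E_k,t_k)$ is at most a constant times the product of the law of $(\mathcal Y,\omega)$ and a uniform law on $\{1/32\le E\le8,\ |t|\le Cw\}$.*

**Proof.** Condition on $\mathcal Y$ and on the unused balls. The used balls have density proportional to $\exp(-\mathcal H-\mathcal U)$ on the allowed set, where $\mathcal H$ is their kinetic energy.

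The composition of the links is injective and preserves $dq\,dp\,dE\,dt$ and $\mathcal H+E$. Both $E$ and $\mathcal U$ change by a bounded amount. Finally, $\omega_k$ is allowed, since the used balls are isolated. ∎

### The states of the trip

**Lemma 4.8.** *With probability $1-o(1)$, no state of a successful trip belongs to the set $\mathcal B_t$ of its grid time.*

**Proof.** Consider an incoming state; outgoing states are symmetric. It consists of $S_L^t\omega_k$ and the light ball. By Lemma 4.7, we may compute with the product law given there. Under that law, $S_L^t\omega_k$ has law $\mu$.

We bound the conditional density of the light ball with respect to $d\zeta$. Its mass contributes at most $V^{2a+\eta}$. Its velocity and its longitudinal position contribute a constant.

Its transversal position is determined by the two walks and the outgoing direction. Different pairs of walks give disjoint sets of positions. By Proposition 4.3(d), this position has density at most

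$$
C(N_0/2)^{-2n}(C_1l)^{(d-1)K}.
$$

Here $K\le2n+6r+O(1)$ and $N_0=c_0\theta l^{d-1}$. The powers of $l$ coming from the ports cancel. The bound is therefore at most $C(C_2/\theta)^{2n}V^{24d}$, with $C_2=C_2(d)$.

Since $n=\lceil3MA_0\log V/\log l\rceil$, for large $l$ we have

$$
(C_2/\theta)^{2n}\le CV^\eta. \tag{4.9}
$$

The light ball lies in a region that holds at most $O^*(R^d)$ balls. By (2.1), the state belongs to $\mathcal B_t$ with probability at most $V^{C_3}T^{-1/4}$, where $C_3=C_3(d,a)$. Sum over the states, and take $A_0$ large. ∎

**Lemma 4.10.** *On successful samples, the first and the last state are tame. This holds uniformly in their grid times, which we may condition on after applying Lemma 4.7.*

**Proof.** Both are incoming states of a terminal link. Under the product law of Lemma 4.7, the source $z_*$ is independent of the configuration. Since $w\to0$, with probability $1-o(1)$ two things hold near $z_*$. There is no other ball of mass at most $V^{-2}$, and the nominal network agrees with the network of the actual centers at the grid time.

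Off this event, the state is dominated, up to a constant, by the following construction. Take $\omega$ with law $\mu$ and a uniform site $z$. Form the network near $z$, ignoring all balls of mass at most $V^{-2}$. Choose a standard edge at $z$ and two ports, with directions in $2^\circ$ cones. Insert a light ball that follows the resulting terminal link, with uniform energy and with uniform longitudinal distance in $[2,5]$ from the first ball. If there is no such edge, or the speeds along the link exceed $\chi$, insert nothing.

Let $k_z(\omega,\zeta)$ be the density of the inserted ball with respect to $\rho\,d\zeta$. Its integral is at most $1$, and it does not depend on the very light balls of $\omega$. A terminal link has $K=2n+1$. Hence the computation in Lemma 4.8 gives $k_z\le CV^{2a+2\eta}$.

By (2.1), the constructed configuration has density at most

$$
W(\omega)=\frac1{\#\{z\}}\sum_z\sum_{\zeta\in\omega}k_z(\omega-\zeta,\zeta)
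$$

with respect to $\mu$. In $\mathbb EW^2$, the terms with two different balls contribute at most $1$, by applying (2.1) twice. The terms with one ball contribute at most $CV^{2a+2\eta}R^{-d}$, which is bounded because $d\alpha>2a$.

Thus each of the two states belongs to a set $Z$ with probability at most $C\mu(Z)^{1/2}+o(1)$. The same bound holds for sets depending on the grid time, with $\sup_t\mu(Z_t)$ in place of $\mu(Z)$. ∎

### Finishing the Proof of Main Lemma 4.1

Let $\Omega_0$ and $\Omega_1$ be the first and the last state. By Lemma 4.8 and Proposition 3.1(ii)–(iii), the values of the corresponding functions $g_t$ at these states differ by at most $2V^2T^{-1/8}\to0$.

Their grid times tend to zero. Therefore Proposition 3.1(i) and Lemma 4.10 give $h(\Omega_0)-h(\Omega_1)\to0$ in probability on successful samples.

The source escapes to infinity in probability. Hence $\Omega_0$ is close to $\omega$, and, by Lemma 4.6, $\Omega_1$ is close to $\Theta_u\omega$. By Lemma 2.4,

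$$
h(\omega)-h(\Theta_u\omega)\to0
$$

in probability on successful samples.

By Lemma 4.4 and the positive density of $\mathcal C$, the conditional probability of success, given $(\omega,u)$, tends in probability to a positive constant on $\mathcal A$. It follows that $h(\omega)=h(\Theta_u\omega)$ for almost all $\omega\in\mathcal A$ and $u\in[\sqrt2,2]$.

As $u$ varies, $c\cos\varphi+u\sin\varphi$ fills an interval, and nearby values of $c$ give overlapping intervals. Thus $h$ is almost everywhere constant in $c$, on the range allowed by $K_0$. Letting $K_0\to\infty$ proves the Main Lemma. ∎

## §5. Proof of Ergodicity

We show that inserting a ball does not change $h$. All identities below hold for almost every $\omega$ and $\zeta=(q,v,m)$. Formula (2.1) allows us to apply almost sure statements to $\omega+\zeta$.

**Lemma 5.1.** *If $z\in\mathcal C(\omega)$ and $|q-c_z|<1$, then $h(\omega+\zeta)$ does not depend on $v$.*

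**Proof.** Fix the centers and the masses of $\omega+\zeta$. The inserted ball is regular, and the boxes near $\mathcal C(\omega)$ remain good.

Consider an edge one of whose ends is a regular heavy ball in $B_{z'}$, where $z'\in\mathcal C(\omega)$. By (E), it is adjacent to a standard edge at $z'$ or at $z'-D\mathbf i$. Following good boxes to distant open sites shows that it is active in $\omega+\zeta$.

The velocities are independent Gaussians. Shifts with $\sum m_i|\psi_i|^2<\infty$ preserve their measure class and act continuously in measure. Hence the shifts all of whose multiples preserve $h$ form a closed subspace. Let $\psi$ be orthogonal to it.

By Main Lemma 4.1, the number $\langle A_e,\psi\rangle/d_e$ is the same for all active edges. It tends to zero along distant edges with heavy ends, so it is zero. Thus $\psi$ preserves the length of every active edge to first order.

Using (E), start from the inserted ball and choose regular heavy balls along any path in $\mathcal C(\omega)$. Choose $2d$ balls in each box, each joined to the preceding $d$ balls. The centers are in general position, so $\psi$ agrees with one infinitesimal rigid motion on this sequence of overlapping simplices.

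Keeping the first simplex fixed, we can reach every box of $\mathcal C(\omega)$. These boxes have positive density, and $\psi$ tends to zero on distant heavy balls. The rigid motion is therefore zero, and $\psi$ vanishes at the inserted ball. So every shift of its velocity preserves $h$. ∎

**Lemma 5.2.** *Let $O,O'$ be small open balls. Suppose that, on an event $\mathcal A$, their convex hull is at distance greater than $1$ from $\omega$, and $h(\omega+\zeta)$ is independent of $v$ for $q\in O\cup O'$. Then, on $\mathcal A$ and for fixed $m$, it is also independent of $q\in O\cup O'$.*

**Proof.** Give the inserted ball the velocity $(q'-q)/t$. With probability tending to one as $t\to0$, it reaches $q'$ without collision, and $S^t\omega\in\mathcal A$. Thus

$$
e^{i\lambda t}h(\omega+(q,\cdot,m))=h(S^t\omega+(q',\cdot,m)).
$$

Let $t\to0$ and apply Lemma 2.4. ∎

Call an open set *transparent* on an event if, on that event, $h(\omega+\zeta)=h(\omega)$ whenever $q$ belongs to the set.

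**Corollary 5.3.** *The unit ball around $c_z$ is transparent on $\{z\in\mathcal C\}$.*

**Proof.** By Lemmas 5.1 and 5.2 and condition (3) of openness, $h(\omega+\zeta)$ has a value $h_m(\omega)$ that is independent of $q$, $v$ and $z\in\mathcal C$. Lemma 2.4 gives

$$
\mathbb E\Big[1_{z\in\mathcal C}\int|h_m-h|\,d\pi\Big]\to0\qquad\text{as }z\to\infty .
$$

Average over $z$ and use the positive density of $\mathcal C$. ∎

**Lemma 5.4.** *Let $O$ be a neighborhood of $x$ that is transparent on an event $\mathcal A$ not depending on the velocities. Let $|x'-x|>1$. Suppose that, on an event $\mathcal A'$, we have $\omega+\zeta\in\mathcal A$ for all $q$ near $x'$. Suppose also that the segment from $x$ toward $x'$, stopped at distance $1$ from $x'$, is at distance at least $1+\epsilon$ from $\omega$. Then, on $\mathcal A'$, $h(\omega+\zeta)$ is independent of $v$ for $q$ near $x'$.*

**Proof.** Insert a projectile near $x$, with small mass $m'$ and with momentum of a fixed size, aimed at $q$. Spread its data over small open sets, so that all laws are absolutely continuous. It hits $\zeta$ almost head-on and returns to $O$ at a time $t$ that tends to zero with $m'$.

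By transparency, we can insert it at time $0$ and remove it at time $t$ without changing $h$. The removal is allowed with probability tending to one, by Lemma 2.4 applied to the indicator of $\mathcal A$.

Let $m'\to0$. Lemma 2.4 shows that $h(\omega+\zeta)$ is unchanged when $\zeta$ receives an arbitrary positive impulse in the direction of the shot. Varying the starting point gives an open cone of directions. ∎

**Lemma 5.5.** *If $q$ lies in an unbounded component of the free set of $\omega$, then $h(\omega+\zeta)=h(\omega)$.*

**Proof.** Fix a site $z$. Let $\Sigma_z$ be the event that $z$ is connected to infinity by open sites in $\{z':z_1'\le z_1\}$. It does not depend on the balls in the half-space

$$
\Pi=\{x:\langle x-c_z,\mathbf i\rangle>6Dl\}.
$$

Let $\phi$ be a polygon, parametrized by length, that goes straight from $c_z$ to $x_z=c_z+7Dl\,\mathbf i$. Afterwards, let it stay in $\Pi$, at distance at least $3$ from $\partial\Pi$. We claim the following.

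*If $\phi(t)\in\Pi$ and $\epsilon\in(0,1)$, then a neighborhood of $\phi(t)$ is transparent on the event that $\Sigma_z$ holds and $\phi([0,t])$ is farther than $1+\epsilon$ from $\omega$.*

On the first segment, apply Lemma 5.4 with $x=c_z$, and then Lemma 5.2.

For a later point, let $t'$ be the first parameter with $|\phi(t')-\phi(t)|=1+\epsilon/2$. Then $t'\le t-1$ and $\phi(t')\in\Pi$. A ball inserted near $\phi(t)$ preserves $\Sigma_z$ and is farther than $1+\epsilon/4$ from $\phi([0,t'])$. By induction on $\lceil t\rceil$, the claim holds at $t'$.

The shot from $\phi(t')$ has length $\epsilon/2$, so Lemma 5.4 gives independence of the velocity near $\phi(t)$. This also applies to the parameters in $[t-1,t]$. Lemma 5.2 then carries transparency from $\phi(t-1)$ to $\phi(t)$. The claim follows.

It remains to find a polygon ending at $q$. Call a unit lattice cube *vacant* if no center is within distance $2$ of it. For small $\rho$, the $*$-clusters of non-vacant cubes have exponential tails. As in §2, there is a unique infinite vacant cluster, and its complement has finite $*$-components. In particular, the free set has a unique unbounded component.

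With positive probability, three events hold together: $\Sigma_z$ occurs; the cubes meeting $[c_z,x_z]$ are vacant; and all non-vacant clusters meeting the ray $x_z+\mathbb R_+\mathbf i$ stay farther than $l$ from $\partial\Pi$. By ergodicity of translations, this happens for infinitely many $z=-k\mathbf i$.

Detouring around these clusters connects $x_z$, inside $\Pi$, to a fixed point of the first coordinate axis lying in the infinite vacant cluster. A bounded free polygon connects that point to $q$, and it lies deep inside $\Pi$ when $k$ is large. Countably many polygons and neighborhoods suffice, so the lemma follows. ∎

### Finishing the Proof of the Theorem

Let $\zeta$ be any ball of $\omega$. Its center lies in a finite $*$-component of the complement of the infinite vacant cluster. Let $Y$ be the set of balls in this component.

Take the ball of $Y$ with the largest first coordinate, and move it in the direction $\mathbf i$. It recedes from the other balls of $Y$. It meets no ball outside $Y$ before it reaches the infinite vacant cluster. By Lemma 5.5, its removal does not change $h$.

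Repeating this, we remove all of $Y$. The same argument applies to $\omega-\zeta$ and $Y-\zeta$. Hence

$$
h(\omega)=h(\omega-Y)=h(\omega-\zeta).
$$

Thus $h$ is almost surely unchanged by the removal of finitely many balls. It is therefore tail measurable, and so constant. The flow has no nonconstant eigenfunction, which means that it is ergodic and weakly mixing. ∎

## Appendix I. The Constants

The constants are chosen in the following order.

1. $D$, $c_0$, $C_1$, $C_2$ and $\theta$ depend only on $d$.
2. The exponents $\gamma$ and $M$ depend only on $d$ and $a$. They are uniform for small $\rho$.
3. The exponents $\alpha,\beta,\eta$ are chosen next, and then $A_0$. The exponent $C_3$ in Lemma 4.8 does not depend on $A_0$ or $l$.
4. The length $l=\theta/\rho$ must be large enough for §2, Proposition 4.3 and (4.9). This determines $\rho_0(d,a)$.
5. With $\rho$ and $\pi$ fixed, we fix $\mathcal A$ and $s$. Only then does $V$ tend to infinity.

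## Appendix II. Contraction and Expansion Estimates

**Proof of Proposition 4.3.** Write the velocity of the light ball after its $j$-th collision as $u_j\sigma_j/\kappa$, with $|\sigma_j|=1$. The values $u_0=u$, $\sigma_0$ and $\sigma_K$ are prescribed.

As unknowns we take the vectors $J_j$, where $\kappa J_j$ is the impulse on the light ball at the $j$-th collision. For the nominal polygon, $|J_j|\ge0.7u$, because consecutive edges are adjacent. We let each $J_j$ vary within $u/10$ of its nominal value.

Given these vectors, define the collision times $t_j$, the collision points $x_j$ and the numbers $u_j$ successively. Let $\bar q_j,\bar v_j$ be the position and velocity of ball $i_j$ just before $t_j$, after it has received its earlier impulses $-\kappa J_k$. Put

$$
x_j=\bar q_j+\frac{J_j}{|J_j|},\qquad u_j^2=u_{j-1}^2+2\kappa\langle J_j,\bar v_j\rangle-\frac{\kappa^2|J_j|^2}{m_{i_j}},
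$$

$$
t_1=t+\frac{\kappa}{u}\langle x_1-y_{i_1},\sigma_0\rangle,\qquad t_{j+1}=t_j+\frac{\kappa}{u_j}|x_{j+1}-x_j| .
$$

The implicit equations for the times have unique solutions, since $\kappa\chi\to0$. For $0<j<K$, let $\sigma_j$ be the direction from $x_j$ to $x_{j+1}$. These quantities describe an orbit with elastic collisions exactly when

$$
J_j=u_j\sigma_j-u_{j-1}\sigma_{j-1},\qquad1\le j\le K. \tag{A.1}
$$

The clearance of the edges excludes any other collision.

The $j$-th right-hand side depends only on $J_1,\dots,J_{j+1}$. Its distance from the nominal value, and its Lipschitz constant in the maximum norm, are at most

$$
\frac C{\theta l}+O^*(\kappa)\le l^{-1/2}.
$$

The contraction principle gives a unique solution, depending smoothly on the data. By time reversal, the outgoing data also determine it.

Elastic scattering is symplectic. For a free light ball with a fixed direction, the form $dp\wedge dq$ restricts to $-dE\wedge dt$. Thus $F$ preserves $\sum dp_i\wedge dq_i-dE\wedge dt$, and hence volume. This proves (a).

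At $\kappa=0$, system (A.1) describes the frozen billiard path, with all $J_j$ multiplied by $u$. The solution changes by $O^*(\kappa)$, and all $t_j-t$ are $O^*(\kappa)$. Substitution into the formulas above gives (b).

For (c), let $\epsilon_j$ be the largest difference between the first $j$ unknowns of the two orbits. Then $\epsilon_j\le l^{-1/2}\epsilon_{j+1}$ for $j\le n$. The first collision points therefore differ by at most $Cl^{-n/2}\le\delta$. The incoming lines are parallel and have the same speed and the same $t$, so (c) follows.

For (d), read the collision equations forward. The angles of incidence stay away from tangency, and the flights have length at most $3Dl+2$. Each collision, together with the following flight, multiplies a variation of the collision points, the directions and the $u_j$ by at most $Cl$. The effect of the recoils is $O^*(\kappa)$ times the earlier variations. This gives $(C_1l)^K$.

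For (e), observe that in the frozen system the $j$-th equation involves only $J_{j-1},J_j,J_{j+1}$. Inside a run, the head-on orbit is an exact solution. By contraction from both sides, the middle impulse of a run of $2r$ bounces is within $O(l^{-r/2})=O(\kappa)$ of its head-on value.

Fixing that impulse at the head-on value separates the equations on its two sides and changes the solution by $O(\kappa)$. Assign half of the impulse to each side. The lengths and impulses of the pieces then add, and they are unchanged by reversal. Two more bounces insert one head-on period at the cut. ∎

## References

[A(1976)] R. Alexander, Time evolution for infinitely many hard spheres, *Commun. Math. Phys.* 49, 217–232.

[A-G-L(1975)] M. Aizenman, S. Goldstein, J. L. Lebowitz, Ergodic properties of an infinite one dimensional hard rod system, *Commun. Math. Phys.* 39, 289–301.

[B-G-Sz-T(2020)] P. Bálint, T. Gilbert, D. Szász, I. P. Tóth, What mathematical billiards teach us about statistical physics?, arXiv:2009.06284.

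[C-L-O(2023)] G. Canestrari, C. Liverani, S. Olla, Heat equation from a deterministic dynamics, arXiv:2310.13338.

[C-M-R-T(2008)] N. Cancrini, F. Martinelli, C. Roberto, C. Toninelli, Kinetically constrained spin models, *Probab. Theory Related Fields* 140, 459–504.

[Ch-D(2009)] N. Chernov, D. Dolgopyat, Brownian Brownian motion I, *Mem. Amer. Math. Soc.* 198.

[D(2019)] D. Dereudre, Introduction to the theory of Gibbs point processes, in *Stochastic Geometry*, Lecture Notes in Math. 2237.

[F-F-L(1994)] J. Fritz, T. Funaki, J. L. Lebowitz, Stationary states of random Hamiltonian systems, *Probab. Theory Related Fields* 99, 211–236.

[G-L(1974)] S. Goldstein, J. L. Lebowitz, Ergodic properties of an infinite system of particles moving independently in a periodic field, *Commun. Math. Phys.* 37, 1–18.

[K-S-Sz(1991)] A. Krámli, N. Simányi, D. Szász, The K-property of three billiard balls, *Ann. of Math.* 133, 37–72.

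[M(1991)] T. Morita, The symbolic representation of billiards without boundary condition, *Trans. Amer. Math. Soc.* 325, 819–828.

[O-V-Y(1993)] S. Olla, S. R. S. Varadhan, H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, *Commun. Math. Phys.* 155, 523–560.

[S-Ch(1986)] Ya. G. Sinai, N. I. Chernov, Entropy of a gas of hard spheres with respect to the group of space-time translations, *J. Soviet Math.* 32, 389–406.

[S-Ch(1987)] Ya. G. Sinai, N. I. Chernov, Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls, *Russian Math. Surveys* 42:3, 181–207.

[S-Sz(1999)] N. Simányi, D. Szász, Hard ball systems are completely hyperbolic, *Ann. of Math.* 149, 35–96.

[Sim(2009)] N. Simányi, Conditional proof of the Boltzmann–Sinai ergodic hypothesis, *Invent. Math.* 177, 381–413.

[Sim(2013)] N. Simányi, Singularities and non-hyperbolic manifolds do not coincide, *Nonlinearity* 26, 1703–1717.

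[Sin(1970)] Ya. G. Sinai, Dynamical systems with elastic reflections, *Russian Math. Surveys* 25:2, 137–189.

[Sin(1972)] Ya. G. Sinai, Ergodic properties of a gas of one-dimensional hard rods with an infinite number of degrees of freedom, *Funct. Anal. Appl.* 6, 35–43.

[T(2013)] Á. Timár, Boundary-connectivity via graph theory, *Proc. Amer. Math. Soc.* 141, 475–480.

[V-Sin(1971)] K. L. Volkovysskii, Ya. G. Sinai, Ergodic properties of an ideal gas with an infinite number of degrees of freedom, *Funct. Anal. Appl.* 5.

[W(1988)] M. Wojtkowski, Measure theoretic entropy of the system of hard spheres, *Ergodic Theory Dynam. Systems* 8, 133–153.
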